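# Caffarelli's dichotomy for the $p$-obstacle problem: a threshold at $p=2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caffarelli proved that a free boundary point of the classical obstacle problem is either regular or a point of zero density of the contact set. We study this dichotomy for $\Delta_pu=f\chi_{\{u>0\}}$, $u\ge0$. It fails for every $1<p<2$ in every dimension $n\ge4$. It holds in the plane for every $p$, and in every dimension for $2\le p<2+\varepsilon_n$. For all $p$ and $n$, and smooth $f$, the free boundary is smooth near regular points.

## 1. Introduction

Let $1<p<\infty$ and $q=p/(p-1)$, and let $f\in C^{0,\gamma}$ be positive. We consider weak solutions of

$$\Delta_pu=f\chi_{\{u>0\}},\qquad u\ge0,\tag{1.1}$$

in a domain of $\mathbb R^n$, $n\ge2$. These are the local minimizers of the convex energy $\int(|\nabla u|^p/p+fu)$ among nonnegative functions. Write $\Lambda=\{u=0\}$ and $\Gamma=\partial\{u>0\}$. A *blow-up* at $x_0\in\Gamma$ is a subsequential limit, as $r\to0$, of

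$$u_{x_0,r}(x)=f(x_0)^{1-q}r^{-q}u(x_0+rx).$$

The point $x_0$ is *regular* if some blow-up equals $\frac1q(x\cdot e)_+^q$ with $|e|=1$. We say that *the dichotomy holds* if, for every solution, each $x_0\in\Gamma$ is either regular or satisfies $|\Lambda\cap B_r(x_0)|=o(r^n)$.

### Previous results

For $p=2$, Caffarelli [2, 3] proved the dichotomy and the regularity of $\Gamma$ near regular points. Higher regularity is due to Kinderlehrer and Nirenberg [13].

For $p\ne2$ the operator is degenerate or singular at every point of $\Gamma$, and much less is known.

- Karp, Kilpeläinen, Petrosyan and Shahgholian [12] proved that $\Gamma$ is porous.
- For Lipschitz $f$, $\Gamma$ has locally finite $\mathcal H^{n-1}$ measure. This is due to Lee and Shahgholian [14] for $p>2$, and to Challal, Lyaghfouri and Rodrigues [5] for all $p$. See [6, 19] for extensions.
- The strongest regularity theorem I know is Andersson's [1]: for $p>2$ and $f\equiv1$, $\Gamma$ is $C^{1,\alpha}$ near $\mathcal H^{n-1}$-almost every point.

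Figalli, Krummel and Ros-Oton [10] found planar corners for $\min\{-\Delta_pu,u-\varphi\}=0$ at critical points of a nonzero obstacle $\varphi$. For $p\ne2$ that problem is not equivalent to (1.1), and Theorem B shows that (1.1) has no planar corners.

### New results

**Theorem A (failure of the dichotomy).** *Let $1<p<2$ and $n\ge4$. There are $c\in(0,\infty)$ and a $q$-homogeneous solution of (1.1) in $\mathbb R^n$, with $f\equiv1$, whose contact set is the double cone $\{|x'|\le c|x_n|\}$.*

The vertex is not regular, and the contact set has positive density there. Adding dummy variables to the example in $\mathbb R^4$ gives an $(n-4)$-dimensional set of such points.

**Theorem B (the dichotomy).** *The dichotomy holds in each of the following cases.*

1. *$n=2$ and $1<p<\infty$.*
2. *$n\ge2$ and $2\le p<2+\varepsilon_n$, where $\varepsilon_n>0$ depends only on $n$.*

*In case 2, the contact sets of all blow-ups at a non-regular point are linear subspaces of the same dimension.*

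**Theorem C (regular points).** *Let $1<p<\infty$ and $n\ge2$. The regular points form a relatively open subset of $\Gamma$, which is a $C^{1,\alpha}$ hypersurface. It is $C^\infty$ if $f$ is. If $f$ is Lipschitz, then $\mathcal H^{n-1}$-almost every point of $\Gamma$ is regular or a point of zero density of $\Lambda$.*

Thus, for $n\ge4$, Caffarelli's theorem survives a small increase of $p$ and fails after any decrease. I do not settle the case $n=3$, $p<2$, nor the case $n\ge3$, $p\ge2+\varepsilon_n$. The constant $\varepsilon_n$ comes from compactness and is not explicit.

### Methods

The proofs use no Weiss-type monotonicity formula and do not assume that blow-ups are homogeneous.

Theorem A is proved by shooting. It is inspired by the cones of Savin and Yu [17] for the nonconvex Alt–Phillips energy with exponent close to $1$, which also appear from dimension four on. Theorem B(1) rests on a doubling of variables. For Theorem B(2) we show that a determinant built from $\nabla u$ decays over intervals of about $1/(p-2)$ dyadic scales. One step uses a second blow-up, in the spirit of Figalli and Serra [11]. Theorem C follows the improvement of flatness of De Silva and Savin [8, 9], and then a hodograph argument as in Carducci and Tortone [4].

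## 2. Preliminaries

A *global solution* is a solution in $\mathbb R^n$ with $f\equiv1$. Put

$$m=p-1,\qquad w=(qu)^{1/q},\qquad X=|\nabla u|^{p-2}\nabla u=w|\nabla w|^{p-2}\nabla w,$$

$$A(\xi)=|\xi|^{p-2}\Big(I+(p-2)\frac{\xi\otimes\xi}{|\xi|^2}\Big).$$

In $\{u>0\}$, equation (1.1) reads

$$w\Delta_pw+|\nabla w|^p=f.\tag{2.1}$$

We use four standard facts. Their constants are locally uniform in $p$.

**(S1)** Solutions satisfy interior $C^{1,\alpha}$ estimates and the Harnack inequality $\sup_{B_r}u\le C(\inf_{B_r}u+r^q)$ [15]. In $\{\nabla u\ne0\}$ they are smooth if $f$ is smooth, and analytic if $f\equiv1$.

**(S2)** Let $W$ be smooth with $\nabla W\ne0$ on the closure of a bounded open set $O$. If $W\Delta_pW+|\nabla W|^p\le f$ in $O\cap\{W>0\}$ and $w\le W_+$ on $\partial O$, then $w\le W_+$ in $O$. The same holds with these three inequalities reversed. This is weak comparison of $u$ with $W_+^q/q$.

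**(S3)** For $x_0\in\Gamma$ we have $cr^q\le\sup_{B_r(x_0)}u\le Cr^q$, and $B_r(x_0)\cap\{u>0\}$ contains a ball of radius $cr$ [12]. In particular $|\Gamma|=0$.

**(S4)** Locally bounded sequences of solutions with $p_j\to p$ and $f_j\to1$ subconverge in $C^1_{\rm loc}$ to solutions. Limits of free boundary points are free boundary points. The characteristic functions of the contact sets converge weakly by the equation, and hence in $L^1_{\rm loc}$.

The blow-ups at a point form a compact set of global solutions, invariant under $v\mapsto v_r:=r^{-q}v(r\,\cdot)$. So a blow-up at $0$ of a blow-up is again a blow-up.

The following is a gradient bound of Modica type [16].

**Lemma 2.1.** *Every global solution satisfies $|\nabla w|\le1$, that is, $|\nabla u|^p\le qu$.*

*Proof.* By (S1) at scale $w(x)$, the number $\theta=\sup|\nabla w|^p$ is finite. Suppose $\theta>1$. Translate and rescale a maximizing sequence so that $w(0)=1$. By (S4) we may then assume that the supremum is attained at $0$.

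Thus $P=\theta u-|\nabla u|^p/q$ has a minimum at $0$, and $u$ is smooth near $0$. The matrix $M=DX=A(\nabla u)D^2u$ has real eigenvalues and trace $1$. We compute

$$A(\nabla u)\nabla P=m(\theta X-MX),\qquad \operatorname{div}(A(\nabla u)\nabla P)=m(\theta-\operatorname{tr}M^2).$$

At $0$, the first identity shows that $\theta$ is an eigenvalue of $M$. The second expression is then at most $m(\theta-\theta^2)<0$, which is impossible at a minimum. ∎

## 3. Proof of Theorem A

Here $0<m<1$ and $k=n-1\ge3$. Write $r=|x'|$ and $z=x_n$.

### Reduction to an ODE

We seek a $1$-homogeneous $w(r,z)$ whose level set $\{w=1\}$ is a curve with arclength $\sigma$, satisfying

$$r'=\sin\vartheta,\qquad z'=\cos\vartheta,\qquad\vartheta'=K.$$

Its tangent is $T=(\sin\vartheta,\cos\vartheta)$ and its normal is $\nu=(\cos\vartheta,-\sin\vartheta)$. Write $(r,z)=s\nu+tT$. Then

$$s=r\cos\vartheta-z\sin\vartheta,\qquad t=r\sin\vartheta+z\cos\vartheta,\qquad s'=-Kt.$$

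On the curve $\nabla w=\nu/s$, so $Z=|\nabla w|^{p-2}\nabla w$ equals $s^{-m}\nu$. Since $Z$ is $0$-homogeneous, $\partial_\nu Z=-(t/s)Z'$. Using $\nu'=-KT$, we obtain

$$\operatorname{div}Z=s^{-m}\Big[\frac{(k-1)\cos\vartheta}r-\Big(1+\frac{mt^2}{s^2}\Big)K\Big].$$

Hence (2.1) with $f\equiv1$ is equivalent to

$$\Big(1+\frac{mt^2}{s^2}\Big)K=\frac{(k-1)\cos\vartheta}r-s^m+\frac1s.\tag{3.1}$$

This is a smooth autonomous system for $(r,z,\vartheta)$ in $\{r>0,\ s>0\}$. We solve it with initial value $(a,0,0)$.

Let $a_*=k^{1/p}$. For $a=a_*$ the solution is the line $r\equiv a_*$. For $a<a_*$ we have $K(0)=k/a-a^m>0$. Define two subsets of $(1,a_*)$:

- $a\in\mathcal I_1$ if, for some $\sigma>0$, $K>0$ on $[0,\sigma]$ and $s(\sigma)<1$;
- $a\in\mathcal I_2$ if, for some $\sigma>0$, $s>1$ on $[0,\sigma]$ and $K(\sigma)<0$.

These sets are open and disjoint. For $a=1$, the function $s$ drops below $1$ immediately while $K>0$. So $\mathcal I_1$ contains all $a$ near $1$.

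### The set $\mathcal I_2$ is nonempty

Let $\eta=-\partial_ar$ at $a=a_*$. Then $-\partial_as=\eta-\sigma\eta'$ and $-\partial_aK=\eta''=:\kappa$. Linearizing (3.1) gives

$$(a_*^2+m\sigma^2)\eta''=(mk+1)\sigma\eta'-pk\eta,\qquad\eta(0)=-1,\quad\eta'(0)=0.$$

Thus $\kappa(0)>0$ and $\kappa'(0)=0$. Differentiating twice,

$$(a_*^2+m\sigma^2)\kappa''+(4m-mk-1)\sigma\kappa'+(2-p)(k-2)\kappa=0.$$

The hypotheses $p<2$ and $k\ge3$ give $(2-p)(k-2)>0$ and $4m-mk-1<0$. Therefore the weight

$$J=(a_*^2+m\sigma^2)^{(4m-mk-1)/(2m)}$$

is bounded, and $(J\kappa')'$ has the sign of $-\kappa$.

If $\kappa\ge0$ on $[0,\infty)$, then $J\kappa'\le-c<0$ for $\sigma\ge1$. This forces $\kappa\to-\infty$, a contradiction. So $\kappa(\sigma_0)<0$ for some $\sigma_0$. Since $a_*>1$, all $a$ slightly below $a_*$ lie in $\mathcal I_2$.

### The intermediate trajectory

By connectedness, some $a\in(1,a_*)$ lies in neither set. Let $[0,\sigma_a)$ be the maximal interval on which $K>0$ and $s>1$.

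On this interval $\vartheta$ increases. It cannot reach $\pi/2$, because then $s=-z<0$. Hence $r\ge a$, $t\ge0$ and $1<s\le a$, and $K$ is bounded.

Suppose $\sigma_a<\infty$. The solution continues past $\sigma_a$, and $0<\vartheta(\sigma_a)<\pi/2$. There are two cases.

- If $s(\sigma_a)=1$, then (3.1) gives $K>0$ there, so $s'<0$. Thus $a\in\mathcal I_1$.
- If $s(\sigma_a)>1$, then $K(\sigma_a)=0$. The right side of (3.1) has derivative $-(k-1)\cos\vartheta\sin\vartheta/r^2<0$ there. Thus $a\in\mathcal I_2$.

Both are excluded, so $\sigma_a=\infty$.

We have $(r/z)'=-s/z^2<0$ and $\tan\vartheta<r/z$. So $\vartheta$ increases to a limit $\vartheta_\infty\in(0,\pi/2)$, and $r/z$ decreases to $c=\tan\vartheta_\infty$. For $\sigma<0$ the solution is the mirror image in $z=0$.

The complete curve therefore meets each ray in $\{r>c|z|\}$ exactly once, transversally, and goes to infinity in both directions. It defines a smooth positive solution $w$ of (2.1) in that cone. This solution tends to $0$ on the boundary, and $|\nabla w|=1/s\le1$.

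Extend $w$ by zero and put $u=w^q/q$. Test $\operatorname{div}X=1$ in $\{w>0\}$ with $\zeta\min(w/\delta,1)$, where $\zeta\in C_c^\infty(\mathbb R^n)$. Since $|X|\le w$, the term containing the gradient of the truncation is at most $\int_{\{0<w<\delta\}}|\zeta|$, which tends to $0$. Hence $\Delta_pu=\chi_{\{u>0\}}$ in $\mathbb R^n$. ∎

## 4. Regular points

We use the following case of a theorem of Terracini, Tortone and Vita [18, Theorem 1.1].

**Lemma 4.1.** *Let $j\ge0$, and let $\mathsf A,\mathsf F\in C^{j,\alpha}(\overline{B_1^+})$, with $\mathsf A$ symmetric and uniformly elliptic. Let $v$ be a bounded weak solution of $\operatorname{div}(x_n^q(\mathsf A\nabla v+\mathsf F))=0$ in the open half-ball. Then $v$ is $C^{j+1,\alpha}$ up to the flat boundary, with local estimates, and $(\mathsf A\nabla v+\mathsf F)\cdot e_n=0$ there.*

The theorem in [18] concerns solutions in the weighted energy space. Bounded solutions qualify because $q>1$: cutting off at $x_n\sim t$ in the Caccioppoli inequality and in the weak formulation produces errors that vanish as $t\to0$.

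Say that $u$ is *$\delta$-flat in $B_r$ in direction $e$* if $(x\cdot e-\delta r)_+\le w\le(x\cdot e+\delta r)_+$ in $B_r$.

**Lemma 4.2.** *Fix $p_0\in(1,\infty)$. For every sufficiently small $\rho>0$ there is $\delta_0>0$ with the following property. Suppose that $|p-p_0|\le\delta_0$, $\delta\le\delta_0$, $|f-1|\le\delta^2$ and $0\in\Gamma$. If $u$ is $\delta$-flat in $B_1$ in direction $e_n$, then it is $\delta/2$-flat in $B_\rho$ in a direction $e$ with $|e-e_n|\le C(n,p_0)\delta$.*

*Proof.* Take a sequence of counterexamples with $\delta_j\to0$ and $p_j\to p_0$.

*Interior convergence.* By (S4), $w_j\to x_n$ in $C^1_{\rm loc}(B_1^+)$. By (2.1), the function $v_j=(w_j-x_n)/\delta_j$ solves, locally in $B_1^+$,

$$\operatorname{div}(A_j\nabla v_j)+b_j\cdot\nabla v_j=O(\delta_j),\qquad A_j\to A(e_n),\quad b_j\to p_0e_n/x_n.$$

So a subsequence converges locally uniformly to a solution $v$ of $\operatorname{div}(x_n^qA(e_n)\nabla v)=0$ with $|v|\le1$, where $q$ and $A$ correspond to $p_0$. By Lemma 4.1, $v$ is bounded in $C^2(\overline{B_{3/4}^+})$ and $\partial_nv=0$ on $\{x_n=0\}$. Extend $v$ evenly.

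*Convergence up to the free boundary.* Fix a small $\sigma>0$. For $z\in\overline{B_{1/2}}\cap\{x_n=0\}$, set

$$O=\{|x'-z'|<\sigma,\ |x_n|<\sigma^2\},\qquad g=C_1\sigma+\frac{3|x'-z'|^2}{\sigma^2}-12nx_n,$$

and $W^\pm=x_n+\delta_j(v(z)\pm g)$. Choose $C_1$, independent of $\sigma$, so that $g\ge|v-v(z)|+\sigma$ in $\overline O$ and $g\ge3$ on the lateral boundary.

For large $j$, uniformly in $z$, we have $(W^-)_+\le w_j\le(W^+)_+$ on $\partial O$. On the lateral boundary this follows from flatness, and on the top from interior convergence. On the bottom all three functions vanish. Moreover,

$$W^\pm\Delta_{p_j}W^\pm+|\nabla W^\pm|^{p_j}=1\pm\delta_j\Big(\frac{6(n-1)W^\pm}{\sigma^2}-12np_j\Big)+O(\delta_j^2).$$

The bracket is at most $-12$, because $W^\pm\le2\sigma^2$. By (S2), $(W^-)_+\le w_j\le(W^+)_+$ in $O$. Evaluating at $x'=z'$ and using that $\sigma$ is arbitrary, we get

$$\big(x_n+\delta_j(v-o(1))\big)_+\le w_j\le\big(x_n+\delta_j(v+o(1))\big)_+\quad\text{in }B_{1/2}.$$

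Since $0\in\Gamma(u_j)$, this forces $v(0)=0$. Thus $|v-\nabla v(0)\cdot x|\le C\rho^2\le\rho/4$ in $B_\rho$, with $\nabla v(0)\perp e_n$. The conclusion then holds for large $j$ with $e$ parallel to $e_n+\delta_j\nabla v(0)$, a contradiction. ∎

**Lemma 4.3.** *Let $u$ be a global solution with $0\in\Gamma$ that vanishes on $B_r\cap\{x_n<0\}$. Then $w=x_n$ in all of $\{x_n\ge0\}$.*

*Proof.* By Lemma 2.1 and (2.1), $w\le(x_n)_+$ in $B_r$ and $\Delta_pw\ge0$ in $\{w>0\}$. At a point of $B_r^+$ where $w=x_n$ we have $\nabla w=e_n$, so the classical strong maximum principle applies nearby. Hence either $w\equiv x_n$ or $w<x_n$ in $B_r^+$.

Suppose $w<x_n$. Let $R=r/4$, and let $y$ satisfy $y_n=R$ and $|y'|\le R$. For $N$ large and $\eta$ small, the function

$$x_n-\eta(|x-y|^{-N}-R^{-N})$$

is nonnegative and $p$-superharmonic in $B_R(y)\setminus B_{R/2}(y)$, and it dominates $w$ on the boundary. Comparison gives $w\le(1-c)(x_n)_+$ near $0$, for some $c\in(0,1)$.

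Now apply (S2) in a small ball $B_\sigma$ with $W=(1-c/2)(x_n+|x'|^2-\eta')$, where $0<\eta'\ll c\sigma^2$. It shows that $w=0$ near $0$, contradicting $0\in\Gamma$.

So $w=x_n$ in $B_r^+$. The interior of $\{w=x_n\}$ is relatively closed in $\{x_n>0\}$, since $w$ is analytic near each of its limit points there. This proves the lemma. ∎

### Proof of Theorem C

*Hölder regularity.* Let $x_0$ be regular, and choose $\rho$ in Lemma 4.2 with $\rho^\gamma\le1/4$. By (S3) and (S4) there is a small $r$ such that, for all $y\in\Gamma$ near $x_0$, the function $u_{y,r}$ is $\delta_0$-flat in $B_1$ and its right side satisfies $|f-1|\le\delta_0^2|x|^\gamma$.

Iterating the lemma gives unit vectors $\nu_y$ such that $w(x)$ lies between the two functions

$$\big(f(y)^{1/p}(x-y)\cdot\nu_y\pm C|x-y|^{1+\alpha}\big)_+,\qquad\rho^\alpha=\tfrac12.$$

So every such $y$ is regular. Comparing the expansions at two points shows that $\nu_y$ is $C^{0,\alpha}$ and that $\Gamma$ is a $C^{1,\alpha}$ graph near $x_0$.

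Let $x\in\{u>0\}$ have distance $d$ from $\Gamma$, attained at $y$. In $B_{d/2}(x)$, the difference between $w$ and its linear part at $y$ solves a uniformly elliptic linear equation, as in Lemma 4.2. Interior estimates then give $w\in C^{1,\alpha}$ up to $\Gamma$, with $|\nabla w|^p=f$ on $\Gamma$.

*Smoothness.* Let $f$ be smooth and $\nu_{x_0}=e_n$. Define $h$ by $w(y',h(y))=y_n$. It is $C^{1,\alpha}$ up to $\{y_n=0\}$ and smooth for $y_n>0$. The energy becomes

$$\int y_n^q\Big(G(\nabla h)+\frac{f(y',h)\,h_n}q\Big)dy,\qquad G(\zeta)=\frac1p(1+|\zeta'|^2)^{p/2}\zeta_n^{1-p},$$

where $D^2G>0$ for $\zeta_n>0$. The Euler–Lagrange equation is

$$\operatorname{div}\big(y_n^q(DG(\nabla h)+Fe_n)\big)=0,\qquad F(y)=\int_0^1t^{q-1}f(y',h(y',ty_n))\,dt.\tag{4.1}$$

Suppose $h\in C^{j,\alpha}$ with $j\ge1$, so that $F\in C^{j,\alpha}$. Differentiating (4.1) tangentially and applying Lemma 4.1 gives $h_i\in C^{j,\alpha}$ for $i<n$. Hence $g=\sum_{i<n}\partial_i[G_i(\nabla h)]\in C^{j-1,\alpha}$. Integrating (4.1) in $y_n$ from $0$ and differentiating again yields

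$$\partial_n\big[G_n(\nabla h)+F\big]=-g+q\int_0^1t^qg(y',ty_n)\,dt\in C^{j-1,\alpha}.$$

Since $G_{nn}>0$, we get $h_{nn}\in C^{j-1,\alpha}$, so $h\in C^{j+1,\alpha}$. By induction $\Gamma$, which is the graph of $h(\cdot,0)$, is smooth.

*Almost every point.* Let $f$ be Lipschitz. By [5, Theorem 1.5], $\Gamma$ has locally finite $\mathcal H^{n-1}$ measure, so $\Lambda$ has locally finite perimeter. By the theorems of De Giorgi and Federer, at $\mathcal H^{n-1}$-almost every point either $\Lambda$ has density $0$ or $1$, or its rescalings converge to a half-space. On $\Gamma$, density $1$ is excluded by (S3). In the half-space case the point is regular by (S4) and Lemma 4.3. ∎

## 5. The plane

**Proposition 5.1.** *For every $1<p<\infty$, the contact set of a global solution in $\mathbb R^2$ is convex.*

*Proof.* Otherwise, after a rigid motion and scaling, $0,e_1\in\Lambda$ and $u=\kappa>0$ at some point between them. By Lemma 2.1,

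$$qu(x)\le\min(|x|,|x-e_1|)^q.\tag{5.1}$$

For $\lambda\in(1,2)$ let $\Psi(z)=\lambda^{q-1}|z|^q/q$, and put

$$h=\sup_{x\in\mathbb R^2,\ \sigma\in[0,1]}\big[u(x)-\Psi(x-\sigma e_1)\big]\in[\kappa,\infty).$$

The function

$$u(x)-\Psi(x-\sigma e_1)-h\Big(\frac\sigma2-\frac{\sigma^2}8\Big)$$

attains a maximum on $\mathbb R^2\times[0,1]$, and this maximum is at least $5h/8$. By (5.1), a maximum point has $0<\sigma<1$.

At this point write $z=x-\sigma e_1$ and $\xi=\nabla u(x)=\nabla\Psi(z)$. Differentiating in $\sigma$ gives $\xi_1\ge h/4\ge\kappa/4$. So $u$ and $\Psi$ are smooth near $x$ and $z$. Varying $x$ alone, and then $x_1$ and $\sigma$ together, gives

$$D^2u\le D^2\Psi=\lambda A(\xi)^{-1},\qquad u_{11}\le-h/4.$$

The two eigenvalues of $A(\xi)D^2u$ are at most $\lambda$ and sum to $1$. So both are at least $1-\lambda$, which means $D^2u\ge-(\lambda-1)A(\xi)^{-1}$. Hence

$$h\le C(\lambda-1)|\xi|^{2-p}.\tag{5.2}$$

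On the other hand, $q\Psi(z)=|\xi|^p/\lambda$ and $qu(x)\ge|\xi|^p$. Therefore $qh\ge(1-1/\lambda)|\xi|^p$. With (5.2) this gives $|\xi|^{2p-2}\le C$.

Thus $\kappa/4\le|\xi|\le C$ independently of $\lambda$. Letting $\lambda\to1$ in (5.2) contradicts $h\ge\kappa$. ∎

**Proof of Theorem B(1).** Suppose $\Lambda$ has positive upper density at $x_0\in\Gamma$. By (S4) and Proposition 5.1, some blow-up has a convex contact set with nonempty interior and with $0$ on its boundary.

Blow up again at $0$. This gives a blow-up of $u$ whose contact set is a closed convex cone $K\ne\mathbb R^2$ with nonempty interior. Apply Lemma 4.3 at a nonzero point of $\partial K$. It shows that $K$ contains the whole supporting line, and that $w$ is the distance to that line on the other side. So $K$ is a half-plane and $x_0$ is regular. ∎

## 6. Exponents slightly above 2

The case $p=2$ of Theorem B(2) is Caffarelli's theorem. From now on

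$$\varepsilon=p-2>0,\qquad\beta=2-q=\frac\varepsilon{1+\varepsilon}.$$

Let $\mathcal S_p$ be the set of global solutions in $\mathbb R^n$ for which $0$ is a non-regular free boundary point. Let $\mathcal S_p^*$ consist of those with $\partial_eu\not\equiv0$ for every $e\ne0$. Both sets are invariant under $u\mapsto u_r$. By Lemma 2.1, their elements satisfy $qu\le|x|^q$ and $|\nabla u|\le|x|^{q-1}$.

The symbol $o(1)$ refers to $\varepsilon\to0$, uniformly in $u$. All sequences have $p_j\downarrow2$, and we pass to subsequences freely. We write $\|\cdot\|_\rho$ for the averaged $L^2$ norm on $B_\rho$, $\omega=x/|x|$, and $\langle\cdot\rangle$ for the average over $S^{n-1}$.

Let $\mathcal B$ be the set of nonnegative symmetric matrices of trace $1$, and let $P_B=\frac12Bx\cdot x$.

**Lemma 6.1.** *Every sequence $u_j\in\mathcal S_{p_j}$ subconverges to some $P_B$ with $B\in\mathcal B$.*

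*Proof.* A limit $u$ is a global solution for $p=2$. If $0$ were regular for $u$, a fixed rescaling of $u_j$ would be $\delta_0$-flat for large $j$. Iterating Lemma 4.2 with $p_0=2$ would make $0$ regular for $u_j$.

So $0$ is not regular for $u$. By [3], $u$ is convex and its contact set has zero density at $0$. That set is therefore null. Thus $\Delta u=1$, and Liouville's theorem gives $u=P_B$. ∎

### 6.1. The linearized equation

For $u\in\mathcal S_p$, set $A=A(\nabla u)$ where $\nabla u\ne0$, and $A=|x|^\beta I$ elsewhere. Write

$$\hat A=|x|^{-\beta}A=I+\varepsilon R,\qquad R_B=\log|B\omega|\,I+\nu_B\otimes\nu_B,\qquad\nu_B=\frac{B\omega}{|B\omega|}.$$

Note that $\hat A\le(1+\varepsilon)I$.

**Lemma 6.2.** *Fix $t<\infty$ and $1<\lambda<2$. The following hold for small $\varepsilon$.*

*(a) $A^{-1}$ and $R$ are uniformly bounded in $L^t_{\rm loc}$. If $u_j\to P_B$, then $R\to R_B$ in $L^t_{\rm loc}$.*

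*(b) Each $\phi=\partial_eu$ lies in $W^{1,\lambda}_{\rm loc}$, and $A\nabla\phi\cdot\nabla\phi\in L^1_{\rm loc}$. The identity*

$$\int A\nabla\phi\cdot\nabla\psi=0\tag{6.1}$$

*holds for $\psi=\phi\zeta$ with $\zeta$ Lipschitz and compactly supported. It also holds for Lipschitz $\psi$ compactly supported in $\{u>0\}$.*

*Proof.* In $\{\nabla u\ne0\}$ we have $\operatorname{div}(A\nabla\phi)=0$ classically. The function $\phi_\delta=\operatorname{sign}(\phi)(|\phi|-\delta)_+$ is supported in this set, so (6.1) holds for $\psi=\phi_\delta\zeta$. Put $\nabla\phi=0$ on $\{\phi=0\}$. Letting $\delta\to0$ gives first

$$\int\zeta^2A\nabla\phi\cdot\nabla\phi\le4\int\phi^2A\nabla\zeta\cdot\nabla\zeta,\tag{6.2}$$

and then (6.1) for $\psi=\phi\zeta$. Taking $\psi=(\phi-\phi_\delta)\zeta$ yields, for compact $K$,

$$\int_{K\cap\{|\phi|<\delta\}}A\nabla\phi\cdot\nabla\phi\le C\delta.$$

Where $0<|\nabla u|\le1$, the equation $\operatorname{tr}(AD^2u)=1$ implies $\sum_iA\nabla u_i\cdot\nabla u_i\ge c$. Hence, as in [5, Lemma 6.4],

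$$|K\cap\{0<|\nabla u|<\delta\}|\le C\delta.$$

Where $\nabla u\ne0$ we have $|A^{-1}|\le C|\nabla u|^{-\varepsilon}$ and $|R|\le C(1+|\log(|x|^{1-q}|\nabla u|)|)$. This gives the bounds in (a). The convergence holds almost everywhere, hence in $L^t_{\rm loc}$.

By Hölder's inequality, $\phi_\delta$ is bounded in $W^{1,\lambda}_{\rm loc}$, so $\phi\in W^{1,\lambda}_{\rm loc}$. Since $X$ is a $C^1$ function of $\nabla u$, we have $\partial_eX=A\nabla\phi$. Differentiating $\operatorname{div}X=1$ in $\{u>0\}$ proves the last assertion. ∎

We use two elementary observations repeatedly.

**Weak compactness.** Let $A_j\to I$ almost everywhere on a bounded set, with $A_j$ bounded and $A_j^{-1}$ eventually bounded in each $L^t$. If $\int A_jG_j\cdot G_j\le C$, then a subsequence satisfies

$$G_j\rightharpoonup G\ \text{ in }L^\lambda\ (\lambda<2),\qquad A_jG_j\rightharpoonup G\ \text{ in }L^2,\qquad\int|G|^2\le\liminf\int A_jG_j\cdot G_j.\tag{6.3}$$

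Indeed, take $G$ to be the weak $L^2$ limit of $A_j^{1/2}G_j$.

**Selection of a scale.** Put $[r]=\max(r,1/r)$ and fix $\kappa>0$. Let $N_j\ge0$ be bounded, continuous and not identically zero on $(0,\infty)$. Let $r_j$ maximize $[r]^{-\kappa}N_j(r)$. Then

$$N_j(\rho r_j)\le[\rho]^\kappa N_j(r_j)\quad\text{for all }\rho>0.\tag{6.4}$$

Moreover, *if $N_j(\rho r_j)/N_j(r_j)\to1$ for every $\rho$, then $r_j\to1$.* Indeed, $r_j\ge\rho>1$ would give $N_j(r_j/\rho)\le\rho^{-\kappa}N_j(r_j)$, and $r_j\le1/\rho$ is symmetric.

### 6.2. Derivatives are almost linear

**Lemma 6.3.** *Let $u_j\in\mathcal S^*_{p_j}$. Along a subsequence there is a subspace $L$ of dimension at most $n-2$ such that each compact set disjoint from $L$ is disjoint from $\Lambda(u_j)$ for large $j$.*

*Proof.* We use the following facts about even solutions of the Signorini problem [7, Theorem 4 and Section 2]. Almgren's frequency is monotone. There is $\kappa\in(0,1)$ such that the only homogeneity in $[2-\kappa,2+\kappa]$ is $2$. The $2$-homogeneous solutions are harmonic polynomials.

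Let $U_e=|x\cdot e|^q/q$ and $N_j(r)=\min_{|e|=1}\|(u_j)_r-U_e\|_1$. Select $r_j$ with this $\kappa$, and replace $u_j$ by $(u_j)_{r_j}$. It suffices to prove, for the new sequence, both the lemma and $N_j(\rho)/N_j(1)\to1$, because then $r_j\to1$.

Let $u_j\to P_B$. If $B$ has rank at least $2$, both claims are immediate with $L=\ker B$.

Otherwise $d_j=N_j(1)\to0$. Rotate so that the minimum at $r=1$ is attained at $e_1$, and put $v_j=(u_j-U_{e_1})/d_j$. By (6.4), summed over dyadic scales, the optimal direction at scale $\rho$ is within $C[\rho]^\kappa d_j$ of $\pm e_1$. Therefore

$$\|v_j\|_1=1,\qquad\|v_j\|_\rho\le C\rho^q[\rho]^\kappa.$$

Subtracting the equations gives

$$\operatorname{div}(\bar A_j\nabla v_j)=-d_j^{-1}\chi_{\Lambda(u_j)},\qquad\bar A_j=\int_0^1A\big((1-t)\nabla U_{e_1}+t\nabla u_j\big)\,dt.$$

Locally $c|x_1|^\beta I\le\bar A_j\le CI$. Also $\bar A_j\to I$ off $H=\{x_1=0\}$, and the contact sets accumulate only on $H$. Since $v_j\le0$ on $\Lambda(u_j)$,

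$$\int\bar A_j\nabla v_j\cdot\nabla(v_j\zeta^2)\le0.$$

This gives local energy bounds. By (6.3), $v_j\to v\in H^1_{\rm loc}$, strongly in $L^2_{\rm loc}$ and weakly in $W^{1,\lambda}_{\rm loc}$.

The limit is superharmonic, harmonic off $H$ and nonnegative on $H$, and it satisfies $\int\nabla v\cdot\nabla(v\zeta^2)\le0$. So it solves the Signorini problem. The optimality of $e_1$ makes $v$ orthogonal in $L^2(B_1)$ to $V=\operatorname{span}\{x_1x_i:i\ge2\}$.

The part of $v$ that is odd in $x_1$ is harmonic. By the growth bounds it lies in $V$, so it vanishes. The same bounds place the frequencies of $v$ at $0$ and at $\infty$ in $[2-\kappa,2+\kappa]$, so both equal $2$. Thus $v$ is a nonzero harmonic quadratic form, even in $x_1$ and nonnegative on $H$. It follows that

$$N_j(\rho)/d_j\to\rho^{-2}\min_{\tilde v\in V}\|v-\tilde v\|_\rho=1,$$

and that $L=H\cap\{v=0\}$ is a subspace of dimension at most $n-2$.

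Let $z\in H\setminus L$. The functions $(v(z)/2-v_j)_+$ are subsolutions for $\bar A_j$ and tend to $0$ in $L^2$ near $z$. Every nonnegative subsolution $g$ satisfies $\|\nabla(\zeta g)\|_{L^\lambda}\le C\|g\nabla\zeta\|_{L^2}$, by the Caccioppoli and Hölder inequalities. For $\lambda$ close to $2$ the Sobolev exponent exceeds $2$, so Moser iteration gives uniform convergence to $0$ near $z$. Hence $v_j>0$, and so $u_j>0$, in a fixed neighborhood of $z$. ∎

**Lemma 6.4.** *Let $u_j\in\mathcal S^*_{p_j}$ and $|e_j|=1$. Along a subsequence, suitable multiples $\phi_j$ of $\partial_{e_j}u_j$ converge in $L^2_{\rm loc}$ to $b\cdot x$ for some $b\ne0$, and*

$$\int_KA(\nabla\phi_j-b)\cdot(\nabla\phi_j-b)\to0\quad\text{for every compact }K.$$

*Proof.* Select $r_j$ for $N_j(r)=\|\partial_{e_j}(u_j)_r\|_1$ and $\kappa=1/2$. Replace $u_j$ by $(u_j)_{r_j}$ and normalize $\|\phi_j\|_1=1$. By (6.2)–(6.4), $\phi_j\to\phi\in H^1_{\rm loc}$, with $\|\phi\|_1=1$ and $\|\phi\|_\rho\le\rho[\rho]^{1/2}$.

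By (6.1) and Lemma 6.3, $\phi$ is harmonic off $L$. Since $L$ has zero capacity, $\phi$ is harmonic everywhere. The growth bounds force $\phi=b\cdot x$. Hence $r_j\to1$, and it is enough to treat the rescaled sequence. Finally, (6.1) gives

$$\int\zeta A\nabla\phi_j\cdot\nabla\phi_j=-\int\phi_jA\nabla\phi_j\cdot\nabla\zeta\to\int\zeta|b|^2.$$

With (6.3) this proves the convergence in energy. ∎

### 6.3. An estimate over many scales

Define $\mathcal M(u)=n\langle\omega\otimes\nabla u(\omega)\rangle$, so that $\mathcal M(P_B)=B$. For $B\in\mathcal B$ define the quadratic form

$$Q_B(b)=\big\langle R_Bb\cdot(b-n(b\cdot\omega)\omega)\big\rangle-\frac{|b|^2}n.$$

It is bounded and continuous in $B$. The logarithms cancel in its trace:

$$\operatorname{tr}Q_B=-n\big\langle(\nu_B\cdot\omega)^2\big\rangle.\tag{6.5}$$

Let $u\in\mathcal S_p^*$ and $e\ne0$. With $s=\log|x|$, write $\phi=\partial_eu=|x|F(s,\omega)$ and decompose

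$$F=\ell+h,\qquad\ell=b(s)\cdot\omega,\qquad h=a(s)+\eta,$$

where $\eta(s,\cdot)$ is orthogonal to constants and linear functions. Then

$$\nabla\phi=b+g,\qquad g=\nabla_\omega\eta+(F_s+h)\omega,\qquad\mathcal M(u_r)e=r^\beta b(\log r).\tag{6.6}$$

Let $B(s)$ be the point of $\mathcal B$ nearest to $\mathcal M(u_{\exp s})$.

For a unit interval $I$, put $\mu_I=\max_I|b|$ and $E_I=\int_I\langle\hat Ag\cdot g\rangle\,ds$. By Lemma 6.4 and scaling, $b$ never vanishes when $\varepsilon$ is small. Moreover, for each fixed $\lambda<2$ and uniformly in $I$ and $e$,

$$\operatorname{osc}_Ib+E_I^{1/2}+\|g\|_{L^\lambda(I\times S^{n-1})}+\|h\|_{W^{1,\lambda}(I\times S^{n-1})}=o(1)\,\mu_I.\tag{6.7}$$

**Proposition 6.5.** *For $-1/\varepsilon\le s_1\le0$ and $J=[s_1,0]$,*

$$|b(s_1)|^2\le|b(0)|^2-2\varepsilon\int_JQ_{B(s)}(b(s))\,ds+o(1)\max_J|b|^2.$$

*Proof.* Normalize $\max_J|b|=1$. By (6.7) we may assume $s_1\in\mathbb Z$. Below, $I$ ranges over unit intervals with integer endpoints, and $E=\sum_{I\subset J}E_I$.

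**Step 1: the energy identity.** Let $\chi(s)$ equal $1$ on $J$ and decrease linearly to $0$ on the two adjacent unit intervals. Taking $\psi=|x|^{-n-\beta}\chi\phi$ in (6.1) gives

$$\int\chi\big\langle\hat A\nabla\phi\cdot(\nabla\phi-(n+\beta)F\omega)\big\rangle\,ds+\int\chi'\big\langle F\hat A\nabla\phi\cdot\omega\big\rangle\,ds=0.$$

The expression inside the first average equals

$$\hat Ag\cdot g+\big\{|b|^2+2b\cdot g-nF(F_s+F)\big\}+\varepsilon Y,$$

where

$$Y=Rb\cdot(b+2g)-nF\,R\nabla\phi\cdot\omega-\frac\beta\varepsilon F\hat A\nabla\phi\cdot\omega.$$

By orthogonality, the braces have average $-n\langle h^2\rangle+\partial_s\langle\ell^2-\frac n2F^2\rangle$.

Use (6.7) with $\lambda>2n/(n+1)$, together with Sobolev's inequality and Lemma 6.2(a). This gives

$$\int_I\langle Y\rangle=\int_IQ_{B(s)}(b)+o(1)\mu_I^2.$$

There are at most $1/\varepsilon$ intervals in $J$, so after multiplication by $\varepsilon$ these errors sum to $o(1)$.

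Integrate the $s$-derivative by parts. The terms containing $\chi'$ are then $\frac12\int\chi'|b|^2+o(1)$, by (6.7). We obtain

$$\frac{|b(0)|^2-|b(s_1)|^2}2=E-n\int_J\big(\langle\eta^2\rangle+a^2\big)+\varepsilon\int_JQ_{B(s)}(b)+o(1).\tag{6.8}$$

It remains to absorb the terms containing $\eta$ and $a$ into $E$.

**Step 2: the higher modes.** We claim that, for small $\varepsilon$,

$$n\int_I\langle\eta^2\rangle\le\tfrac23E_I.\tag{6.9}$$

Otherwise, after normalization, there is a sequence with $\int_I\langle\eta^2\rangle=1$ and $E_I\le3n/2$.

The tangential part of $g$ is $\nabla_\omega\eta$. Also, $\eta_s+\eta$ is obtained from $g\cdot\omega$ by removing its constant and linear parts. So $\eta$ is bounded in $W^{1,\lambda}$ and subconverges in $L^2$. By (6.3), the limit satisfies $\int_I\langle|\nabla_\omega\eta|^2\rangle\le3n/2$. This is impossible, because spherical harmonics of degree at least $2$ have eigenvalue at least $2n$.

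**Step 3: the constant mode.** Fix $\kappa\in(0,1)$. Subspaces of codimension at least $2$ have zero capacity. So Lemma 6.3, scaling and a partition of unity in $s$ give, for small $\varepsilon$, a locally Lipschitz function $\Theta(s,\omega)\in[0,1]$ that vanishes near $\Lambda$ and satisfies

$$\|1-\Theta\|_{L^4(I\times S^{n-1})}+\|\nabla_{s,\omega}\Theta\|_{L^2(I\times S^{n-1})}\le\kappa\quad\text{for all }I.$$

Let $y(s)$ solve

$$y''-ny'+(n-1)y=a\chi_J,\qquad y=0\ \text{ for }s\ge0.$$

The characteristic roots are $1$ and $n-1$. So $y$ is the convolution of $a\chi_J$ with a kernel which, together with its derivative, is $O(\exp(-3|s|/4))$. With $y_I=\|y\|_{C^1(I)}$ and $d_I=\operatorname{dist}(I,J)$, it follows that

$$\sum_Iy_I^2\exp(d_I)\le C\int_Ja^2.\tag{6.10}$$

By (6.7), $\mu_I\le C\exp(d_I/4)$. These bounds justify the test functions and integrations by parts below as $s\to-\infty$.

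For a function $\psi(s,\omega)$, put $\mathcal D\psi=\nabla_\omega\psi+(\psi_s+(1-n)\psi)\omega$ and

$$\mathcal T(\psi)=\int\big\langle\hat A\nabla\phi\cdot(\mathcal D\psi-\beta\psi\omega)\big\rangle\,ds.$$

Testing (6.1) with $|x|^{1-n-\beta}y\Theta$ gives $\mathcal T(y\Theta)=0$. Thus $\mathcal T(y)=\mathcal T(y(1-\Theta))$.

Integration by parts gives $\int\langle b\cdot\mathcal D\psi\rangle=-\int\langle(b'\cdot\omega)\psi\rangle$. Since $R$ is bounded in $L^2$ on each $I\times S^{n-1}$,

$$\mathcal T(\psi)=\int\big\langle\hat Ag\cdot\mathcal D\psi-(b'\cdot\omega)\psi\big\rangle\,ds+O(\varepsilon)\sum_I\mu_I\|\psi\|_{H^1(I\times S^{n-1})}.\tag{6.11}$$

By (6.6), $b'=n\langle(g\cdot\omega)\omega\rangle$. So on $I\times S^{n-1}$ we have $\|\hat Ag\|_{L^2}+\|b'\|_{L^{4/3}}\le CE_I^{1/2}$, and (6.11) gives

$$|\mathcal T(y(1-\Theta))|\le C\sum_I\big(\kappa E_I^{1/2}+\varepsilon\mu_I\big)y_I.$$

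Next, $\langle g\cdot\omega\rangle=a'+a$ and $\|\hat Ag-g\|_{L^1(I\times S^{n-1})}\le C\varepsilon\mu_I$. So (6.11) also gives

$$\mathcal T(y)=\int(a'+a)\big(y'-(n-1)y\big)+O(\varepsilon)\sum_I\mu_Iy_I=-\int_Ja^2+O(\varepsilon)\sum_I\mu_Iy_I.$$

Combine the last two displays with (6.10) and the Cauchy–Schwarz inequality:

$$\int_Ja^2\le C\sum_I\big(\kappa^2E_I+\varepsilon^2\mu_I^2\big)\exp(-d_I)\le C\kappa^2E+o(1).$$

Here we used $\varepsilon^2|J|\le\varepsilon$, and (6.7) outside $J$. The constant $C$ does not depend on $\kappa$. Choose $\kappa$ with $nC\kappa^2\le1/3$. Then (6.8) and (6.9) prove the proposition. ∎

### 6.4. Decay of the determinant

Put $D(u)=|\det\mathcal M(u)|$ and $\delta_n=n^{-n}/4$.

**Proposition 6.6.** *For each sufficiently small $\varepsilon>0$ there are $\rho,\theta\in(0,1)$ such that every $u\in\mathcal S_p$ has these properties.*

1. *$D(u)>0$ if and only if $u\in\mathcal S_p^*$.*
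2. *If $D(u)\ge\delta_n$, then $u>0$ on $\partial B_1$.*
3. *$D(u_r)\le2D(u)$ for $\rho\le r\le1$.*
4. *If $D(u)\le\delta_n$, then $D(u_\rho)\le\theta D(u)$.*

*Proof.* Property 1 follows from (6.6) and the nonvanishing of $b$. Property 2 follows from Lemma 6.1. For the others we may assume $u\in\mathcal S_p^*$.

Fix a small $\tau>0$ depending only on $n$, and then take $\varepsilon$ small. Put $s_1=-\tau/\varepsilon$ and $\rho=\exp s_1$. Since $Q_B$ is bounded, Proposition 6.5 and scaling give

$$|b(s)|\le(1+C\tau)|b(t)|\qquad(s_1\le s\le t\le0)$$

for every $e$. By (6.6),

$$D(u_{\exp s})\le(1+C\tau)D(u_{\exp t}).\tag{6.12}$$

This proves property 3.

For property 4 we may assume $D(u_\rho)\ge(1-\tau)D(u)$. Let

$$T(s)=\exp(-\beta s)\,\mathcal M(u_{\exp s})\,\mathcal M(u)^{-1},$$

the linear map sending $b(0)$ to $b(s)$. Its norm is at most $1+C\tau$. By (6.12), $|\det T(s)|\ge1-C\tau$. So all its singular values are $1+O(\tau)$.

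By property 3, $\det B(s)\le3\delta_n$ on $[s_1,0]$. The average $\langle(\nu_B\cdot\omega)^2\rangle$ equals $1$ only for $B=I/n$, whose determinant is $4\delta_n$. By (6.5) and compactness, there is $c_0=c_0(n)>0$ such that $\operatorname{tr}Q_{B(s)}\ge-n(1-c_0)$.

Sum Proposition 6.5 as $b(0)$ runs through an orthonormal basis. With the arithmetic–geometric mean inequality this gives

$$|\det T(s_1)|^{2/n}\le\frac1n\operatorname{tr}\big(T(s_1)^{\mathsf T}T(s_1)\big)\le1+2(1-c_0)\tau+C\tau^2+o(1).$$

Since $\rho^{2\beta}=\exp(-2\tau/(1+\varepsilon))$, we conclude that

$$\Big(\frac{D(u_\rho)}{D(u)}\Big)^{2/n}\le1-2c_0\tau+C\tau^2+o(1)\le1-c_0\tau.\qquad∎$$

### 6.5. Proof of Theorem B(2)

Choose $\varepsilon_n$ so that Proposition 6.6 holds in dimensions $2,\dots,n$ whenever $0<\varepsilon<\varepsilon_n$. Let $x_0$ be a non-regular free boundary point of a solution of (1.1), and let $\mathcal K\subset\mathcal S_p$ be its set of blow-ups. For $v\in\mathcal K$ let $V(v)$ be the span of the values of $\nabla v$, and let $k=\max_{\mathcal K}\dim V(v)$.

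If $k=1$, each $v\in\mathcal K$ is one-dimensional and non-regular at $0$. So $v=|x\cdot e|^q/q$, and its contact set is a hyperplane.

Suppose $k\ge2$. Define $D_k(v)$ by applying $D$ to the restriction of $v$ to a $k$-dimensional subspace containing $V(v)$. If that subspace is not unique, the value is $0$ for every choice. Thus $D_k$ is well defined and continuous on $\mathcal K$. By property 1, $D^*=\max_{\mathcal K}D_k>0$.

We claim that $D_k>\delta_k$ on $\mathcal K$. Otherwise, iterating property 4 gives $\min_{\mathcal K}D_k=0$. Choose $v^{(r)}\in\mathcal K$ with $u_{x_0,r}-v^{(r)}\to0$ in $C^1_{\rm loc}$ as $r\to0$, and put $d(r)=D_k(v^{(r)})$. Then

$$\liminf_{r\to0}d(r)=0,\qquad\limsup_{r\to0}d(r)=D^*.$$

If $r_j\to0$, $u_{x_0,r_j}\to v$ and $t_j\to t>0$, then $d(t_jr_j)\to D_k(v_t)$.

Fix $0<\delta<\min(\delta_k,D^*/3)$. By compactness and properties 3 and 4, for all sufficiently small $r$,

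$$d(r)\le\delta\quad\Longrightarrow\quad d(\rho r)\le\delta\ \text{ and }\ d\le3\delta\text{ on }[\rho r,r].$$

Start from a small $r$ with $d(r)\le\delta$ and iterate. This gives $\limsup_{r\to0}d(r)\le3\delta<D^*$, a contradiction. The claim follows.

By property 2 and the scale invariance of $\mathcal K$, each $v\in\mathcal K$ has contact set $V(v)^\perp$, a subspace of dimension $n-k$. So in all cases the contact sets of the blow-ups are null. By (S4), $|\Lambda\cap B_r(x_0)|=o(r^n)$. ∎
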